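\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Spf}{Spf}
\newcommand{\Z}{\mathbb Z}
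\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathfrak X}
\newcommand{\A}{\mathbb A}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tN}{\widetilde N}
\newcommand{\tH}{\widetilde H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title[Bloch's conjecture up to finite index]{Bloch's conjecture up to finite index for birational automorphisms of hyper-K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective hyper-K\"ahler variety of $K3^{[n]}$, generalized Kummer or OG10 type. We prove that a subgroup of finite index in $\Bir(X)$ acts trivially on $\CH_0(X)$. This is Bloch's conjecture for symplectic birational automorphisms up to finite index. It requires no condition on the N\'eron--Severi lattice and no description of $X$ as a moduli space.

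The proof works in any deformation type, provided that $X$ has a twisted Fourier--Mukai partner with kernel of nonzero rank and that a very general polarized deformation of $X$ contains a uniruled divisor. When $\Bir(X)$ is infinite, derived autoequivalences make the spin group of $U\oplus\NS(X)$ act on the Chow groups. A correspondence built from rational curves then shows that the spin group of $\NS(X)$ fixes every zero-cycle.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a projective hyper-K\"ahler variety of dimension $2n$ over $\C$, with symplectic form $\sigma$. Every holomorphic form on $X$ is a polynomial in $\sigma$. According to Bloch and Beilinson, the effect of a birational automorphism on $\sigma$ should therefore determine its effect on zero-cycles.

\begin{conjecture}\label{conj:bloch}
If $g\in\Bir(X)$ satisfies $g^*\sigma=\sigma$, then
\[
 g_*=\id\qquad\text{on }\CH_0(X).
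\]
\end{conjecture}

Such a $g$ is called symplectic. The symplectic elements have finite index in $\Bir(X)$. So the conjecture predicts that $\Bir(X)$, which is often infinite, acts on $\CH_0(X)$ through a finite group. This finiteness is the subject of the present paper.

\subsection{Summary of known results}

\begin{theorem}\label{thm:previous}
Conjecture~\ref{conj:bloch} is known when:
\begin{enumerate}[leftmargin=*]
\item $X$ is a K3 surface \cite{Voisin,HuyFinite,DL,LYZ,CL};
\item $X$ is the variety of lines on a cubic fourfold and $g$ preserves the Pl\"ucker polarization \cite{Fu};
\item $X$ is a moduli space of stable objects on a K3 surface of Picard number at least three, or $X$ is of $K3^{[n]}$ type and $g$ preserves a Lagrangian fibration \cite{LYZ}.
\end{enumerate}
\end{theorem}

For abelian surfaces and related applications, see \cite{CLZ}. The three cases are proved as follows.

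\subsubsection*{1}
Huybrechts \cite{HuyChow} showed that the cohomological action of an autoequivalence of a K3 surface determines its action on Chow groups. The problem is then to generate an orthogonal group by isometries that are known to fix zero-cycles of degree zero. Li--Yu--Zhang \cite{LYZ} did this in Picard number at least three. Chen--Li \cite{CL} treated anisotropic lattices of rank two, using that the relevant spin group is $\mathrm{SL}_2$ over a real quadratic field.

\subsubsection*{2}
Fu spreads the graph of $g$ over the family of all cubics with the given symmetry.

\subsubsection*{3}
Li--Yu--Zhang transfer the problem to a K3 surface, possibly twisted, on which $X$ parametrizes objects.

\medskip
In general there is no such surface, and there are two obstacles to arguing on $X$ itself. First, Huybrechts' proof uses homological dimension two. Second, a line bundle on a K3 surface acts trivially on homologically trivial cycles, and this is why unipotent isometries act trivially there. In higher dimension line bundles do not have this property. Writing $g$ as a product of unipotent elements therefore does not determine its action on zero-cycles.

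\subsection{Main results}

Put $N=\NS(X)_\Q$, with the Beauville--Bogomolov form, and $\tN=U_\Q\oplus N$, where $U$ is the hyperbolic plane. The group $\Spin(\tN)$ acts on $H^*(X,\Q)$ by the work of Looijenga--Lunts and Verbitsky. Consider two conditions on $X$.
\begin{enumerate}[leftmargin=2.5em]
\item[(F)] There are a projective hyper-K\"ahler variety $Y$, Brauer classes $\alpha$ on $X$ and $\alpha'$ on $Y$, and an equivalence $D^b(X,\alpha)\to D^b(Y,\alpha')$ whose kernel has nonzero rank.
\item[(U)] For some ample class $A$, a very general deformation of $(X,A)$ contains a uniruled divisor.
\end{enumerate}

\begin{theorem}\label{thm:derived}
Let $X$ satisfy \textup{(F)} and \textup{(U)}. Assume that $\rho(X)\geq3$, or that $\rho(X)=2$ and $N$ is anisotropic. Then the cohomological action of $\Spin(\tN)$ lifts to an algebraic representation $\theta$ on $\CH^*(X)_\Q$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
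\item a subgroup of finite index in $\Aut D^b(X,\alpha)$ acts on $\CH^*(X)_\Q$ through $\theta$;
\item $\Spin(N)$ acts trivially on $\CH_0(X)_\Q$.
\end{enumerate}
\end{theorem}

For all other N\'eron--Severi lattices, $\Bir(X)$ is finite. The result for birational automorphisms therefore needs no lattice hypothesis.

\begin{theorem}\label{thm:main}
Let $X$ be a projective hyper-K\"ahler variety of $K3^{[n]}$, generalized Kummer or OG10 type, or any projective hyper-K\"ahler variety satisfying \textup{(F)} and \textup{(U)}. Then the subgroup
\[
 \{g\in\Bir(X): g_*=\id\text{ on }\CH_0(X)\}
\]
has finite index in $\Bir(X)$. Here $\CH_0(X)$ has integral coefficients.
\end{theorem}

Thus there is an integer $k\geq 1$ such that $g^k(x)$ is rationally equivalent to $x$, for every $g\in\Bir(X)$ and every point $x$ at which $g^k$ is defined. For translations no power is needed.

\begin{corollary}\label{cor:translation}
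Let $X$ be as in Theorem~\ref{thm:main}. If $g\in\Bir(X)$ acts by translations on the general fibers of a Lagrangian fibration, then $g_*=\id$ on $\CH_0(X)$.
\end{corollary}

\begin{remark}
We do not prove Conjecture~\ref{conj:bloch} in full. It remains to show that the finite group through which the symplectic automorphisms act is trivial. The type OG6 is omitted because we do not know (F) for it. For the Kummer and OG10 types, (F) is taken from the recent preprints \cite{DWZ,HS}.
\end{remark}

\subsection{Unipotent isometries and rational curves}

The representation $\theta$ is constructed from the line bundles on $X$ and on $Y$, which give two opposite groups of unipotent isometries of $\tN$. To lift the relations between them to Chow groups, we extend Huybrechts' theorem to higher dimension. As in \cite{HMS,HuyChow}, we deform the kernel in a non-projective direction. We also deform it in the gerby direction of Toda \cite{Toda}, so that only sheaves of finite length survive. Lifts of this Lie algebra action to Chow groups were constructed for Hilbert schemes of K3 surfaces by Oberdieck \cite{Oberdieck}; see also \cite{NOY}.

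Part (ii) of Theorem~\ref{thm:derived} does not follow from group theory. It rests on the following statement, which is the main new ingredient.

\begin{theorem}[=Proposition~\ref{prop:levi}]
Let $X$ satisfy \textup{(U)}, with $\rho(X)\geq2$. Suppose that $\so(\tN)$ acts on $\CH^*(X)_\Q$, extending multiplication by divisors, and that $\so(N)$ preserves $\CH_0(X)_\Q$. Then $\so(N)$ annihilates $\CH_0(X)_\Q$.
\end{theorem}

The proof uses the correspondence formed by pairs of points lying on a common rational curve. It kills zero-cycles and commutes with the divisors orthogonal to $A$, and it computes the product of $A$ with any one-cycle.

\subsection*{Organization of the paper}
Section~\ref{sec:lattices} collects what we need about the extended Mukai space and its unipotent isometries. Section~\ref{sec:rigidity} studies autoequivalences that preserve the grading of cohomology, and constructs $\theta$.

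Section~\ref{sec:curves} treats rational curves and proves Theorem~\ref{thm:derived}. Section~\ref{sec:types} verifies (F) and (U) for the three deformation types and proves Theorem~\ref{thm:main}.

From now on Chow groups have rational coefficients.

\section{Orthogonal transformations of the Mukai space}\label{sec:lattices}

\subsection{The Looijenga--Lunts--Verbitsky algebra}

Write $H^2=H^2(X,\Q)$ and $x^2=(x,x)$. Set
\[
 \tH(X)=\Q\ba\oplus H^2\oplus\Q\bb,\qquad \tN=\Q\ba\oplus N\oplus\Q\bb,
\]
where $\ba$ and $\bb$ are isotropic, orthogonal to $H^2$, and $(\ba,\bb)=-1$. For $x\in H^2$ define $e_x\in\so(\tH(X))$ by
\[
 e_x(\ba)=x,\qquad e_x(z)=(x,z)\bb\quad(z\in H^2),\qquad e_x(\bb)=0.
\]
Define $f_x$ by exchanging $\ba$ and $\bb$. Let $h$ act by $-2,0,2$ on the three summands. Then
\begin{equation}\label{eq:bracket}
 [e_x,f_y]=\tfrac12(x,y)h+x\wedge y,\qquad (x\wedge y)(z)=(y,z)x-(x,z)y .
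\end{equation}

By \cite{LL,Verbitsky}, $\so(\tH(X))$ acts faithfully on $H^*(X,\Q)$. The element $e_x$ acts by cup product with $x$, the element $h$ acts on $H^k$ by $k-2n$, and $\so(H^2)$ acts by derivations. For any deformation of $X$, the operator equal to $p-q$ on $H^{p,q}$ belongs to $\so(H^2)_\C$. In particular, $\Spin(N)$ acts by automorphisms of the graded ring $H^*(X,\Q)$ that fix $\sigma$ and the class of a point.

We also use that $\Bir(X)\to O(H^2(X,\Z))$ has finite kernel, consisting of automorphisms \cite[Proposition~9.1]{HuyBasic}. A birational automorphism is symplectic exactly when it acts trivially on $N^\perp\subset H^2$.

\subsection{Twisted equivalences}

We represent each Brauer class by a $\mu_r$-gerbe, and regard twisted sheaves as sheaves of weight one on it. They then have Atiyah classes, and Chern characters in the rational Chow ring. Multiplying the gerbe by the gerbe of roots of a line bundle leaves the category unchanged and multiplies $\ch$ by $\exp(B)$. Every $B\in N$ occurs in this way.

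An equivalence $\Phi:D^b(X,\alpha)\to D^b(Y,\alpha')$ has a kernel $\K$ by \cite{CS}. We put
\[
 \Phi^{\CH}=\ch(\K)\sqrt{\operatorname{td}_{X\times Y}}\in\CH^*(X\times Y)
\]
and write $\Phi^H$ for its action on cohomology. Both are compatible with composition.

Since $\mu_r$ is \'etale, the twist $\alpha^{-1}\boxtimes\alpha$ is canonically trivial on the formal neighborhood of the diagonal. Hence the Hochschild cohomology ring of $(X,\alpha)$ and its Hochschild homology module are those of $X$.

\begin{lemma}[Taelman]\label{lem:taelman}
Conjugation by $\Phi^H$ is an isomorphism $\so(\tH(X))\to\so(\tH(Y))$. It is induced by a similitude $\varphi:\tH(X)\to\tH(Y)$ that identifies the algebraic parts. The kernel has nonzero rank if and only if $(\varphi\bb,\bb)\neq0$.
\end{lemma}

\begin{proof}
Choose twisted vector bundles $V$ on $X$ and $V'$ on $Y$. Tensoring with them acts on Hochschild homology through the invertible classes $\ch(V)$ and $\ch(V')$. The functor $V'^\vee\otimes\Phi(V\otimes-)$ is untwisted, so \cite[Theorem~1.2]{MS} applies to it. It follows that $\Phi$ acts on Hochschild homology by $\Phi^H$, under the Todd-modified Hochschild--Kostant--Rosenberg isomorphism.

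With this compatibility, the proofs of \cite[Theorems~A and B]{Taelman} apply without change. They show that $\Phi^H$ identifies the two Lie algebras, and also the subrings generated by $H^2$. These subrings are the spaces of harmonic tensors in $\operatorname{Sym}^n\tH$. By \cite[Section~4]{Taelman}, $\Phi^H$ restricts on them to a multiple of $\operatorname{Sym}^n\varphi$, for a Hodge similitude $\varphi$. The class of a point corresponds to a multiple of $\bb^n$. So the rank is a nonzero multiple of $(\varphi\bb,\bb)^n$.
\end{proof}

\subsection{Unipotent isometries}

The next identity is the orthogonal analogue of writing a diagonal matrix of $\mathrm{SL}_2$ as a product of four elementary matrices.

\begin{lemma}\label{lem:word}
Let $x,x'\in N$ satisfy $x^2=x'^2\neq0$. Put $y=2(x'-x)/x^2$ and $y'=y-\frac12y^2x'$. Then
\[
 w(x,x')=\exp(-f_{y'})\exp(-e_{x'})\exp(f_y)\exp(e_x)
\]
fixes $\ba$ and $\bb$.
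\end{lemma}

\begin{proof}
We have $(x,y)+\frac14x^2y^2=0$ and $x'=x+\frac12x^2y$. Hence
\[
 \exp(f_y)\exp(e_x)\ba=\ba+x'+\tfrac12x'^2\bb=\exp(e_{x'})\ba .
\]
So the product of the last three factors fixes $\ba$. It sends $\bb$ to an isotropic vector whose pairing with $\ba$ is $-1$ and whose component in $N$ is $y'$. The only such vector is $\exp(f_{y'})\bb$.
\end{proof}

\begin{theorem}[Raghunathan, Venkataramana \cite{Ragh,Venk}; see also \cite{BM}]\label{thm:RV}
Let $\mathbf G$ be a $\Q$-simple algebraic group of real rank at least two. Let $\mathbf U^\pm$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. If a subgroup of an arithmetic subgroup of $\mathbf G(\Q)$ contains lattices in $\mathbf U^+(\R)$ and $\mathbf U^-(\R)$, then it is arithmetic.
\end{theorem}

Suppose that
\begin{equation}\label{eq:hyp}
 \rho(X)\geq3,\qquad\text{or}\qquad\rho(X)=2\text{ and $N$ is anisotropic}.
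\end{equation}
Then $\Spin(\tN)$ is $\Q$-simple of real rank two. In rank two this is the observation on which \cite{CL} is based. Moreover, arithmetic subgroups of $\Spin(N)$ and of $\SO(N)$ are Zariski dense. This follows from Borel's density theorem if $\rho(X)\geq3$, and from Pell's equation if $\rho(X)=2$.

\section{The action of autoequivalences on Chow groups}\label{sec:rigidity}

\subsection{Formal deformations}

Put $R=\C[[t]]$ and $R_k=R/t^{k+1}$. Let $V$ be a smooth projective variety with a $\mu_r$-gerbe $\alpha$. Let $\mathfrak V$ be a formal deformation of $V$ over $R$, with reductions $V_k$ over $R_k$. The Gauss--Manin connection identifies $H^*_{\mathrm{dR}}(V_k/R_k)$ with $H^*(V,\C)\otimes R_k$.

A class $\beta\in H^2(V,\C)$ has an image in $H^2(\mathfrak V,\OO)$. So it defines a $\mathbb G_m$-gerbe $\alpha\exp(t\beta)$ on $\mathfrak V$ that restricts to $\alpha$ on $V$. In the next lemma, lifts are twisted by this gerbe, and factors of $2\pi i$ are suppressed. The lemma is a form of the semiregularity theorem \cite{BF03,Pridham}; the proof is the Chern--Weil argument of \cite{BLM}.

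\begin{lemma}\label{lem:obstruction}
Let $P$ be an $\alpha$-twisted perfect complex on $V$ with a given lift to $V_{k-1}$, where $k\geq1$. Let $o\in\Ext^2(P,P)$ be the obstruction to extending this lift to $V_k$. Then $\tr(o\circ\exp\at(P))=0$ if and only if
\[
 e^{-t\beta}\ch(P)\in\bigoplus_pF^pH^{2p}_{\mathrm{dR}}(V_k/R_k).
\]
\end{lemma}

\begin{proof}
By GAGA we may work analytically. Let $\mathcal A$ be the algebra of smooth forms on $V$ with coefficients in $R_k$. Let $I$ be the differential ideal generated by the $(1,0)$-forms of $V_k$. Twisted perfect complexes on $V_k$ are described by graded smooth $\alpha$-twisted bundles with a superconnection over $\mathcal A/I$ of total degree one and curvature $t\beta$; see \cite{Block}.

Extend the superconnection of the given lift to a superconnection $\mathbb D$ over $\mathcal A$, of total degree one. Then
\[
 \Theta:=\mathbb D^2-t\beta=\Theta_1+t^k\tilde o,
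\]
where $\Theta_1$ has coefficients in $I$ and $\tilde o$ represents $o$. Modulo $(I^2,t)$, the form $\Theta_1$ represents $\at(P)$. The closed form $\str(\Theta^p)/p!$ represents the part of degree $2p$ of $e^{-t\beta}\ch(P)$. Since $t^{2k}=0$,
\[
 \str(\Theta^p)\equiv p\,t^k\str(\tilde o\,\Theta_1^{p-1})\pmod{I^p}.
\]
The Hodge--de Rham spectral sequence of $V_k/R_k$ degenerates and has free terms. Hence $t^kH^{p+1}(V,\Omega^{p-1})$ injects into $H^{2p}(\mathcal A/I^p)=H^{2p}_{\mathrm{dR}}/F^p$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:semiregular}
Let $\K$ be the kernel of an autoequivalence of $D^b(X,\alpha)$. Then $o\mapsto\tr(o\circ\exp\at(\K))$ is injective on $\Ext^2(\K,\K)$.
\end{lemma}

\begin{proof}
The Serre dual of this map is the part of degree $4n-2$ of the map
\[
 \bigoplus_{i,j}H^i(X\times X,\textstyle\bigwedge^jT_{X\times X})\longrightarrow\Ext^*(\K,\K)
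\]
given by contraction with $\exp\at(\K)$. Restrict it to the classes pulled back from the second factor. By \cite{BF08}, this restriction is the composite of the Hochschild--Kostant--Rosenberg isomorphism with the convolution map $\Ext^*(\OO_\Delta,\OO_\Delta)\to\Ext^*(\K,\K)$. The latter is bijective because $\K$ is invertible.
\end{proof}

\subsection{Autoequivalences preserving the grading}

\begin{proposition}\label{prop:rigidity}
Let $\Psi\in\Aut D^b(X,\alpha)$. Suppose that $\psi=\Psi^H$ is the action of an element of $\Spin(N)(\Q)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is a symplectic $g\in\Bir(X)$ such that $\Psi^{\CH}=g_*$ on $\CH_0(X)$.
\item If some $g_0\in\Bir(X)$ induces $\psi$ on $H^2$, then $g$ can be chosen to do so as well.
\item If $\psi=\id$, then $\Psi^{\CH}$ is the graph of an automorphism acting trivially on $H^2$.
\end{enumerate}
\end{proposition}

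\begin{proof}
Let $\K$ be the kernel of $\Psi$. Write $X_1$ for the source and $X_2$ for the target.

\smallskip\noindent\emph{Step 1: a deformation on which sheaves have finite support.}
There are only countably many rational cohomology classes. So we can choose $\kappa\in H^1(X,T_X)$ and $\beta\in\C\bar\sigma$ with the following property: if $c\in H^*(X,\Q)$ and $\kappa\lrcorner c=\pm\beta c$, then $c$ is killed by $\bar\sigma$ and by all of $H^1(X,T_X)$. Let $\X_2$ be the completion of a one-parameter deformation of $X$ with Kodaira--Spencer class $\kappa$. Equip it with the twist $\alpha\exp(t\beta)$.

We claim that every $R$-flat coherent twisted sheaf on $\X_2$ has finite support. Let $P$ be its special fiber. Lemma~\ref{lem:obstruction} with $k=1$ gives $\kappa\lrcorner\ch(P)=\pm\beta\ch(P)$. So the leading term $c$ of $\ch(P)$ is killed by $\bar\sigma$ and by $H^1(X,T_X)$. Being real, it is also killed by $\sigma$. Contraction is a derivation, so $(\kappa'\lrcorner\sigma)c=0$ for every $\kappa'\in H^1(X,T_X)$. Thus $c$ is killed by a K\"ahler class. But $c$ is the class of an effective cycle on the top-dimensional components of the support of $P$. This support is therefore finite.

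\smallskip\noindent\emph{Step 2: deforming the kernel.}
Let $\X_1$ be the deformation of $X$ whose period is obtained from that of $\X_2$ by applying $\psi^{-1}$. It exists by the local Torelli theorem. Conjugation by $\psi$ matches the Hodge operators of the two families. Hence $\ch(\K)$ remains of Hodge type on $\mathfrak W=\X_1\times_R\X_2$.

Let $\beta_i$ be the pullback of $\beta$ from $X_i$. Since $\psi$ is a ring automorphism fixing $\beta$, we have $(\beta_2-\beta_1)\ch(\K)=0$. By Lemmas~\ref{lem:obstruction} and~\ref{lem:semiregular}, $\K$ lifts to all orders, with twist $(\alpha^{-1}\boxtimes\alpha)\exp(t\beta_2-t\beta_1)$. The derived inverse limit of the lifts is a twisted perfect complex $\widehat\K$ on $\mathfrak W$.

Let $\F^i$ be the quotient of $\mathcal H^i(\widehat\K)$ by its $t$-power torsion. A coherent sheaf $T$ killed by a power of $t$ satisfies $[T/tT]=[\ker(t|_T)]$ in the Grothendieck group of the special fiber. Therefore
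\begin{equation}\label{eq:Kclass}
 [\K]=\sum_i(-1)^i[\F^i/t\F^i].
\end{equation}

\smallskip\noindent\emph{Step 3: the generic fiber.}
Let $R'$ be the integral closure of $R$ in a finite extension $K'$ of $\C((t))$. Let $x\in\X_1(R')$, with reduction $x_0$. The restriction $\widehat\K_x$ is a twisted perfect complex on $\X_2\otimes R'$, with special fiber $\Psi(\OO_{x_0})$. This fiber has nonzero Chern character, so $\widehat\K_x[1/t]\neq0$. By Step~1, $\widehat\K_x[1/t]$ has cohomology of finite length.

By semicontinuity, $\widehat\K_x[1/t]$ has no negative self-extensions, and its endomorphisms are the scalars $K'$. The second property shows that it is supported at one point. A nonzero map from its top to its bottom cohomology would give a negative self-extension, unless these lie in the same degree. Hence $\widehat\K_x[1/t]$ is a shift of the structure sheaf of one $K'$-point.

Let $\mathfrak Z_i\subset\mathfrak W$ be defined by the annihilator of $\F^i$. Its structure sheaf has no $t$-torsion. Take an affine \'etale chart $\Spf B$ of $\mathfrak W$ on which the twist is trivial. Every closed point of $\operatorname{Spec}B[1/t]$ lies over some $x$ as above. By the local criterion of flatness and Nakayama's lemma, near such a point $\widehat\K[1/t]$ is a cyclic module placed in one degree and flat over $\X_1[1/t]$. Consequently $\mathfrak Z_i[1/t]$ is flat of relative dimension zero over $\X_1[1/t]$, and $\F^i[1/t]$ is invertible on it.

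Suppose that $\F^i\neq0$. Then the special fiber of $\mathfrak Z_i$ has pure dimension $2n$. Moreover, $p_{1*}\OO_{\mathfrak Z_i}$ is a nonzero torsion-free coherent sheaf on $\X_1$, so its rank $d_i$ is positive. For general $x_0$ the total length of $\widehat\K_x[1/t]$ is $\sum d_i$. Hence exactly one $\F=\F^i$ is nonzero, and $d_i=1$. Write $\mathfrak Z=\mathfrak Z_i$.

\smallskip\noindent\emph{Step 4: proof of \textup{(i)}.}
By \eqref{eq:Kclass},
\[
 \Psi^{\CH}=\pm Z+(\text{cycles of dimension}<2n),\qquad Z=\Gamma_g+\sum_jZ_j .
\]
Here $Z$ is the effective cycle of $\F/t\F$, the component $\Gamma_g$ is the graph of a rational map $g$, and no $Z_j$ dominates $X_1$. As $\psi$ preserves degrees and fixes the class of a point, the sign is $+$ and $Z_*=\psi$.

On a dense open subset of $X_1$ we have $g^*\sigma=Z^*\sigma=\sigma$, so $g$ is dominant. Since $\psi(1)=1$, the cycle $Z$ has degree one over $X_2$. Thus $g$ is birational and symplectic. A zero-cycle can be moved off the images of the $Z_j$ in $X_1$, and correspondences of dimension less than $2n$ kill zero-cycles. This proves (i).

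\smallskip\noindent\emph{Step 5: proof of \textup{(ii)}.}
For a very ample class $H$ we have $g_{0*}H=Z_*H=g_*H+D$, where $D=\sum Z_{j*}H$ is effective. Both $g_{0*}$ and $g_*$ are isometries, so
\[
 0=(D,g_{0*}H+g_*H)=(g_0^*D,H)+(g^*D,H).
\]
A nonzero effective divisor pairs positively with $H$. Hence $D=0$, and $g_*=\psi$ on $N$. Both maps are the identity on $N^\perp$.

\smallskip\noindent\emph{Step 6: proof of \textup{(iii)}.}
By Step~5 with $g_0=\id$, the map $g$ acts trivially on $H^2$, so it is an automorphism. The cycles $Z$ and $\Gamma_g$ then have the same degree with respect to the ample class $p_1^*H+p_2^*H$, namely that of the diagonal. Hence $Z=\Gamma_g$.

It follows that $\mathfrak Z$ is finite over $\X_1$. The algebra $p_{1*}\OO_{\mathfrak Z}$ is torsion-free of rank one and $\X_1$ is regular, so $\mathfrak Z\simeq\X_1$. The double dual of $\F$ on $\mathfrak Z$ is a twisted line bundle, and it agrees with $\F$ after inverting $t$. Therefore $[\K]$ is the class of a twisted line bundle $L$ on $\Gamma_g$. By Riemann--Roch, $\Psi^{\CH}$ is the pushforward of $\exp c_1(L)$ from $\Gamma_g$. Since $\psi(1)=1$ and $\CH^1(X)$ injects into $H^2$, we get $c_1(L)=0$.
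\end{proof}

\subsection{The representation of the spin group}\label{subsec:spin}

Assume (F) and \eqref{eq:hyp}. Let $\A=\CH^*(X\times X)$ be the ring of correspondences. For $x\in N$, let $E_x\in\A$ be multiplication by $x$.

Let $\Phi$ be the equivalence in (F). By Lemma~\ref{lem:taelman}, $\varphi^{-1}\bb$ is an isotropic vector of $\tN$ that is not orthogonal to $\bb$. It is thus proportional to $\exp(e_B)\ba$ for some $B\in N$. After changing the gerbe that represents $\alpha$, we may assume $B=0$. For each $y\in N$ there is then a unique $D\in\NS(Y)_\Q$ such that
\[
 F_y:=(\Phi^{\CH})^{-1}\circ E_D\circ\Phi^{\CH}\in\A
\]
acts on cohomology by $f_y$. The $E_x$ are nilpotent and commute with each other, and the same holds for the $F_y$.

Choose an even lattice $M$ of full rank in $N$ such that $\exp E_x$ and $\exp F_x$ come from line bundles on $X$ and on $Y$, for all $x\in M$. Let $G\subset\A^\times$ be the group generated by these exponentials. Every element of $G$ has the form $\Psi^{\CH}$ with $\Psi\in\Aut D^b(X,\alpha)$.

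\begin{proposition}\label{prop:lie}
There is a homomorphism of Lie algebras $\so(\tN)\to\A$ that sends $e_x$ to $E_x$ and $f_x$ to $F_x$.
\end{proposition}

\begin{proof}
Fix $x\in M$ with $x^2\neq0$. For $\gamma\in\SO(N)$ put $w_\gamma=w(x,\gamma x)$, as in Lemma~\ref{lem:word}. Let $W_\gamma\in\A^\times$ be the same word formed with $E$ and $F$. It is a polynomial function of $\gamma$ with values in a finite-dimensional subspace of $\A$. We claim that
\begin{equation}\label{eq:conj}
 W_\gamma E_z=E_{w_\gamma z}W_\gamma,\qquad W_\gamma F_z=F_{w_\gamma z}W_\gamma\qquad(z\in N).
\end{equation}

Suppose first that $\gamma\in\SO(M)$ and $\gamma x-x\in\frac12x^2M$. Then $W_\gamma\in G$, and $w_\gamma$ preserves $M$. For $z\in M$ and $j\in\Z$, the element
\[
 W_\gamma\exp(jE_z)W_\gamma^{-1}\exp(-jE_{w_\gamma z})\in G
\]
acts trivially on cohomology. By Proposition~\ref{prop:rigidity}(iii), it takes only finitely many values. It is polynomial in $j$, so it equals $1$. The same argument applies to $F_z$, and \eqref{eq:conj} follows for these $\gamma$. They form a subgroup of finite index in $\SO(M)$, which is Zariski dense. So \eqref{eq:conj} holds for all $\gamma$.

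Let $\mathfrak n\subset\A$ be the vector space of those $Q$ that act on cohomology by an element $r\in\so(N)$ and satisfy $[Q,E_z]=E_{rz}$ and $[Q,F_z]=F_{rz}$ for all $z$. Differentiating \eqref{eq:conj} at $\gamma=1$ gives
\[
 \exp(-\operatorname{ad}E_x)F_y-F_y-\tfrac12x^2E_y\in\mathfrak n\qquad\text{for all }y\perp x .
\]
Replace $x$ by $kx$, with $k$ a positive integer, and take the coefficient of $k$. This gives $[E_x,F_y]\in\mathfrak n$.

Now consider the trilinear map
\[
 P(x,y,z)=[[E_x,F_y],E_z]-E_{(x,y)z+(y,z)x-(x,z)y}.
\]
We have shown that it vanishes on a Zariski dense subset of the irreducible quadric $(x,y)=0$. Thus $P(x,y,z)=(x,y)P_0(z)$ for a linear map $P_0$. Since the $E_x$ commute, $P$ is symmetric in $x$ and $z$. So $(x,y)P_0(z)=(z,y)P_0(x)$. As $\dim N\geq2$, we can choose $y\perp z$ and $x$ with $(x,y)\neq0$. Hence $P_0=0$. The same argument determines $[[E_x,F_y],F_z]$.

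Therefore the elements $E_x$, $F_y$ and $[E_x,F_y]$ span a finite-dimensional Lie algebra $\mathfrak l$, in which $[E_x,F_y]$ acts on the generators as $[e_x,f_y]$ does. In particular $\mathfrak l$ is perfect. The cycle class map $\mathfrak l\to\so(\tN)$ is surjective. Its kernel lies in the span of the $[E_x,F_y]$ and commutes with the generators, so it is central. A perfect central extension of a semisimple Lie algebra is trivial.
\end{proof}

The Lie algebra $\so(\tN)$ is spanned by conjugates of the $e_x$ and $f_x$ under unipotent elements, and these have nilpotent images in $\A$. By the Poincar\'e--Birkhoff--Witt theorem, $\so(\tN)$ generates a finite-dimensional subalgebra of $\A$. So Proposition~\ref{prop:lie} integrates to an algebraic homomorphism
\[
 \theta:\Spin(\tN)(\Q)\longrightarrow\A^\times .
\]

Let $\Gamma\subset\Spin(\tN)(\Q)$ be generated by $\exp e_x$ and $\exp f_x$ for $x\in M$. Then $G=\theta(\Gamma)$. The group $\Gamma$ preserves $\Z\ba\oplus M\oplus\Z\bb$, so it is arithmetic by Theorem~\ref{thm:RV}. Consequently
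\begin{equation}\label{eq:gamma0}
 \Gamma_0=\Gamma\cap\Spin(N)(\Q)
\end{equation}
is arithmetic in $\Spin(N)$, and hence Zariski dense.

\section{Rational curves and zero-cycles}\label{sec:curves}

\subsection{The correspondence defined by rational curves}

The cycle below is an analogue of the Steinberg correspondences that occur in the quantum cohomology of symplectic varieties \cite{BMO}. We obtain it by specialization from Picard number one.

\begin{proposition}\label{prop:steinberg}
Let $(X,A)$ satisfy \textup{(U)}, with $\rho(X)\geq2$. There are a cycle $S\in\CH^{2n}(X\times X)$ and a rational number $\lambda>0$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $S$ annihilates $\CH_0(X)$;
\item $E_AS=\lambda E_A$ on $\CH_1(X)$;
\item $SE_H=E_HS$ for every $H\in N$ orthogonal to $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth curve $T$, a point $0\in T$, and a polarized family $\mathcal X\to T$ with $\mathcal X_0=X$ that passes through a very general deformation of $(X,A)$. Its very general fiber has Picard number one and contains a uniruled divisor.

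The relative space of stable maps is proper. So there are an integral variety $\Sigma$, projective and flat over $T$ of relative dimension $2n-2$, and a family of stable maps of genus zero
\[
 p:\mathcal C\to\Sigma,\qquad\ev:\mathcal C\to\mathcal X,
\]
such that the general fiber of $p$ is $\mathbb P^1$ and $\ev$ is generically finite onto its image. Denote fibers over $0$ by a subscript, and put
\[
 S=(\ev\times\ev)_*[\mathcal C_0\times_{\Sigma_0}\mathcal C_0],\qquad D=\ev_*[\mathcal C_0].
\]
The divisor $D$ is the specialization of a nonzero effective divisor on a very general fiber. Hence $D=\mu A$ with $\mu>0$.

(i) The cycle $S$ does not dominate the first factor.

(ii) For $C\in\CH_1(X)$, put $\eta=\ev^*C\cap[\mathcal C_0]\in\CH_0(\mathcal C_0)$. Then $S(C)=\ev_*p^*p_*\eta$. For a point $c\in\mathcal C_0$, the cycle $\ev_*p^*[p(c)]$ is a connected union of rational curves through $\ev(c)$. Its product with $A$ is therefore $d[\ev(c)]$, where $d>0$ is the $A$-degree of the curves. Hence
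\[
 A\cdot S(C)=d\,\ev_*\eta=d\,D\cdot C=d\mu\,A\cdot C .
\]

(iii) We may assume that $H$ is the class of a line bundle. It has degree zero on the curves of the family. Let $\mathcal Y\to\mathcal C\times_\Sigma\mathcal C$ be the birational modification that carries the family of two-pointed stable maps. It is integral and flat over $T$, and $S=(\ev_1,\ev_2)_*[\mathcal Y_0]$. It suffices to prove that
\begin{equation}\label{eq:commute}
 (\ev_2^*H-\ev_1^*H)\cap[\mathcal Y_0]=0 .
\end{equation}

Let $y\in\mathcal Y_0$, and let $\nu$ be a node of its curve that separates the two marked points. Let $d_\nu$ be the degree of $H$ on the side containing the first point. Let $\tau_\nu$ be the smoothing parameter of $\nu$, a function on an \'etale neighborhood of $y$ in $\mathcal Y$.

If $d_\nu\neq0$, then near $y$ the function $\tau_\nu$ vanishes only on $\mathcal Y_0$. Otherwise the node would persist over a very general point of $T$. There every curve class is proportional to $(A,-)$, and so it is killed by $H$. The local equations $\prod_\nu\tau_\nu^{d_\nu}$ therefore define a Cartier divisor $\Delta$ on $\mathcal Y$ that is supported on $\mathcal Y_0$.

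On $\mathcal Y_0$ we have the divisor relation of \cite[Theorem~1]{LP}:
\[
 \ev_2^*H-\ev_1^*H=c_1(\OO(\Delta))|_{\mathcal Y_0}.
\]
To recall its proof, work on the smooth stack of two-pointed nodal curves of genus zero, with integer weights of sum zero on the components. For each boundary divisor, take the side not containing the first point, with multiplicity the weight of the other side. The sum of these divisors on the universal curve has the weights as its multidegree. Its pullback differs from $H$ by a line bundle from the base, and restriction to the two sections gives the relation.

Intersection of Cartier divisors is commutative \cite[Theorem~2.4]{Fulton}. Hence $\Delta\cdot[\mathcal Y_0]=\mathcal Y_0\cdot[\Delta]$ in $\CH_*(\mathcal Y_0)$. The right side is zero, because $\Delta$ is supported on $\mathcal Y_0$ and $\OO(\mathcal Y_0)$ is trivial there. This proves \eqref{eq:commute}.
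\end{proof}

\subsection{The action on zero-cycles}

\begin{proposition}\label{prop:levi}
Let $X$ satisfy \textup{(U)}, with $\rho(X)\geq2$. Suppose that $\so(\tN)$ acts on $V=\CH^*(X)$, with $e_x$ acting by $E_x$. If $\so(N)$ preserves $\CH_0(X)$, then it annihilates $\CH_0(X)$.
\end{proposition}

\begin{proof}
The $E_x$ are nilpotent of bounded order. So $V$ is a direct sum of finite-dimensional representations, and $h$ has finitely many eigenvalues on it. We call these eigenvalues weights, and write $v_j$ for the component of $v$ of weight $j$. We do not assume that the weights are compatible with the grading by dimension.

Take a nonzero $H\in N$ orthogonal to $A$. Then $H^2<0$. By \eqref{eq:bracket}, $e_H$, $h$ and a multiple of $f_H$ form an $\mathfrak{sl}_2$-triple. So for $m\geq0$, the operator $e_H^m$ is injective in weights at most $-m$, and surjective onto weights at least $m$. Put
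\[
 r=[e_A,f_H]=A\wedge H\in\so(N).
\]

Let $z\in\CH_0(X)$ be nonzero, and let $m$ be the smallest weight with $z_m\neq0$. We claim that $rz_m=0$. All the $e_x$ kill $z$, hence they kill $z_m$, and $m\geq0$. In particular $rz_m=e_Af_Hz_m$. If $m=0$, then $f_Hz_0=0$ and the claim holds. So assume $m\geq1$.

The cycle $z$ lies in the image of $e_H^m$. This operator is homogeneous for the grading by dimension, so we can write
\[
 z=e_H^mu\qquad\text{with }u\in\CH_m(X).
\]
By injectivity, $u_j=0$ for $j<-m$, and $u_{-m}$ is a nonzero multiple of $f_H^mz_m$. Hence
\begin{equation}\label{eq:lowest}
 e_H^{m-1}u_{-m}=c\,f_Hz_m\qquad\text{with }c\neq0 .
\end{equation}

By Proposition~\ref{prop:steinberg}(i) and (iii), $e_H^mS(u)=S(z)=0$. So all weights of $S(u)$ are greater than $-m$. Apply Proposition~\ref{prop:steinberg}(ii) to the one-cycle $e_H^{m-1}u$:
\[
 \lambda\,e_Ae_H^{m-1}u=e_AS(e_H^{m-1}u)=e_Ae_H^{m-1}S(u).
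\]
All weights on the right are greater than $m$. By \eqref{eq:lowest}, the component of weight $m$ on the left is $\lambda c\,e_Af_Hz_m$. This proves the claim.

The operator $r$ preserves $\CH_0(X)$ and commutes with $h$. By the claim, it strictly increases the smallest weight of a zero-cycle. So it is nilpotent on $\CH_0(X)$. On the other hand, $A$ and $H$ span a nondegenerate plane. Hence $r$ is a semisimple element of $\so(\tN)$, and it acts semisimply on $V$. Therefore $r=0$ on $\CH_0(X)$. The elements $A\wedge H$ generate $\so(N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:derived}}

Let $\theta$, $G$, $\Gamma$ and $\Gamma_0$ be as in \S\ref{subsec:spin}. By Proposition~\ref{prop:rigidity}(i), $\theta(\Gamma_0)$ preserves $\CH_0(X)$. Since $\Gamma_0$ is Zariski dense in $\Spin(N)$, so does $\so(N)$. The group $\Spin(N)$ is connected, so Proposition~\ref{prop:levi} gives (ii).

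For (i), let $G'\supset G$ be the image of $\Aut D^b(X,\alpha)$ in $\A^\times$. Tensoring with one fixed twisted bundle makes all the kernels untwisted. So the matrices $\Psi^H$ have bounded denominators, and $G'$ preserves a lattice in $H^*(X,\Q)$. By Lemma~\ref{lem:taelman}, conjugation defines a homomorphism
\[
 G'\longrightarrow\Aut(\so(\tN)).
\]
Its image lies in an arithmetic group. As $\Gamma$ is arithmetic, the image of $G$ has finite index in that of $G'$.

It remains to see that the kernel is finite. On cohomology, its elements preserve the Mukai pairing and the Hodge decomposition, and they commute with a Lefschetz operator. By the Hodge--Riemann relations they preserve a positive definite form. They also preserve a lattice, so they act on cohomology through a finite group. By Proposition~\ref{prop:rigidity}(iii), only finitely many elements of $G'$ act trivially on cohomology. Hence $G$ has finite index in $G'$.\qed

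\section{Varieties of \texorpdfstring{$K3^{[n]}$}{K3[n]}, Kummer and OG10 type}\label{sec:types}

\subsection{Fourier--Mukai partners}

Condition (F) is supplied by the hyperholomorphic kernels that were used to prove the $D$-equivalence conjecture. In each type, one locally free kernel is deformed along diagonal twistor paths to an arbitrary member of the deformation class.

\begin{theorem}[\cite{MarkmanIso,KK,MSYZ} for $K3^{[n]}$, \cite{DWZ} for Kummer, \cite{HS} for OG10]\label{thm:F}
Let $X$ be projective, of $K3^{[n]}$, generalized Kummer or OG10 type. Then there is an equivalence $D^b(X,\alpha)\simeq D^b(Y,\alpha')$, with $Y$ a projective hyper-K\"ahler variety, whose kernel is a twisted vector bundle.
\end{theorem}

\subsection{Uniruled divisors}

\begin{proposition}\label{prop:U}
Let $X$ be projective, of $K3^{[n]}$, generalized Kummer or OG10 type, with $\rho(X)\geq2$. Then $X$ satisfies \textup{(U)}.
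\end{proposition}

\begin{proof}
For the first two types, every polarized variety outside finitely many components of the moduli spaces contains a uniruled divisor \cite{CMP,MP}. Since $\rho(X)\geq2$, there are primitive ample classes of arbitrarily large square, and (U) follows.

Let $X$ be of OG10 type, and let $A$ be any primitive ample class. We use three facts.
\begin{itemize}[leftmargin=*]
\item The lattice $H^2(X,\Z)$ is $U^3\oplus E_8(-1)^2\oplus A_2(-1)$ \cite{Rapagnetta}.
\item The walls of the movable cone are defined by the primitive classes of square $-2$, and by those of square $-6$ and divisibility $3$. The remaining walls of the ample cone are defined by classes of square $-4$ or of divisibility $3$ \cite{MO}.
\item Each wall of the movable cone is orthogonal to a prime exceptional divisor $P$. A dense open subset of $P$ has a proper fibration over a symplectic variety of dimension $2n-2$. The general fiber has class $-2(P,-)/P^2$, and is either a smooth rational curve or a union of two homologous ones \cite{MarkmanSurvey,MarkmanPex}.
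\end{itemize}

By Eichler's criterion, $A^\perp$ contains a copy of $U$. Choose a primitive $c\in U$ with $c^2=-4A^2-2$. This class has divisibility one and defines no wall. By the Torelli theorem, there is a polarized deformation $(X',A)$ of $(X,A)$ with $\NS(X')=\Z A\oplus\Z c$.

The class $2A+c$ has square $-2$. The isometry equal to $-1$ on $U$ and to $1$ on $U^\perp$ fixes $A$ and permutes the walls. So the movable cone of $X'$ is bounded by two walls, defined by primitive classes $jA\pm kc$ with $j,k>0$. Let $P_\pm$ be the corresponding prime exceptional divisors, and $\ell_\pm$ their general fibers.

For both kinds of wall classes $\varepsilon$, the class $-2(\varepsilon,-)/\varepsilon^2$ is primitive in $H_2(X',\Z)$. Hence $P_\pm=jA\pm kc$, and the curves $\ell_\pm$ are irreducible. Moreover, $\ell_++\ell_-$ is proportional to $(A,-)$, and $\ell_+\cdot P_->0$.

Some component of $P_+\cap P_-$ therefore dominates the base of $P_+$. The form $\sigma^{n-1}$ does not vanish on this component, so it also dominates the base of $P_-$. Its general points give a family, of dimension $2n-2$, of stable maps $\ell_+\cup\ell_-\to X'$.

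This family is dense in a component of the space of stable maps. Indeed, $X'$ is not uniruled, so a smoothing of these curves would sweep out an irreducible divisor containing both $P_+$ and $P_-$, which is impossible. For the same reason, deformations of $\ell_\pm$ stay in $P_\pm$, where they are fibers. The node then lies in $P_+\cap P_-$ and determines the curve.

By \cite[Proposition~3.1]{CMP}, a component of dimension $2n-2$ of the space of stable maps of genus zero deforms along the whole locus where its class remains algebraic. Here this locus is the deformation space of $(X',A)$. The evaluation map is quasi-finite at a general point of our family, so the deformed curves still sweep out a divisor.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:translation}}

By Roitman's theorem \cite{Roitman}, the integral Chow group of zero-cycles of $X$ is torsion-free. So we may use rational coefficients. Let $\Bir_s(X)$ be the group of symplectic birational automorphisms. It has finite index in $\Bir(X)$, and $\Bir_s(X)\to O(\NS(X))$ has finite kernel. If \eqref{eq:hyp} fails, then $O(\NS(X))$ is finite and there is nothing to prove.

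Assume \eqref{eq:hyp}. Conditions (F) and (U) hold, either by hypothesis or by Theorem~\ref{thm:F} and Proposition~\ref{prop:U}. The image $\overline\Gamma_0\subset\SO(N)$ of the group \eqref{eq:gamma0} is arithmetic. So
\[
 \mathcal B=\{g_0\in\Bir_s(X):g_{0*}|_N\in\overline\Gamma_0\}
\]
has finite index in $\Bir(X)$.

Let $g_0\in\mathcal B$, and let $\gamma\in\Gamma_0$ lift $g_{0*}|_N$. Then $\theta(\gamma)=\Psi^{\CH}$ for an autoequivalence $\Psi$. By Proposition~\ref{prop:rigidity}(i) and (ii), there is $g\in\Bir(X)$ that acts as $g_0$ on $H^2$ and as $\theta(\gamma)$ on $\CH_0(X)$. By Theorem~\ref{thm:derived}(ii), $g$ acts trivially on $\CH_0(X)$. Thus $g_0$ acts on $\CH_0(X)$ in the same way as $g^{-1}g_0$, which lies in the finite kernel of $\Bir(X)\to O(H^2)$. This proves Theorem~\ref{thm:main}.

Finally, let $g$ be as in Corollary~\ref{cor:translation}. The group $\CH_0(X)$ is generated by points of general fibers. On such a fiber, $g_*-\id$ is the Pontryagin product with a zero-cycle of degree zero. By Bloch's theorem \cite{Bloch}, $(g_*-\id)^{n+1}=0$. By Theorem~\ref{thm:main}, $g_*$ has finite order. Hence $g_*=\id$.\qed

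\end{document}
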